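\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
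\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}

\title[Existential closedness for Tate uniformization]{Existential closedness and quasiminimality for Tate uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the graph of the Tate uniformization $\phi_q$ has Zariski dense intersection with every free and rotund subvariety of $\GG_m^n\times E_q^n$, both over $\CC_p$ and over $\CC$.
This is the analog for $\phi_q$ of Zilber's exponential-algebraic closedness conjecture, and it removes the blurring from a theorem of Eterovi\'c and Vermeulen.
The solutions are obtained by evaluating convergent power series at powers of $q$.
We deduce that the field $\CC_p$ expanded by $\phi_q$ itself is quasiminimal.
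\end{abstract}

\maketitle

\section{Introduction}

Existential closedness problems ask which algebraic varieties meet the graph of a given transcendental function.
The model case is Zilber's conjecture \cite{Zil05} that every free and rotund subvariety of $\GG_a^n\times\GG_m^n$ meets the graph of complex exponentiation.
Bays and Kirby \cite{BK18} showed that this conjecture implies that $(\CC,+,\cdot,\exp)$ is quasiminimal, so that its definable subsets in one variable are countable or co-countable.
To our knowledge both statements are open.
Solutions are known to exist under assumptions on the projection of the variety to $\GG_a^n$, for example when it is dominant \cite{BM17,AKM23} or a curve \cite{MM24}, and for products with a linear space \cite{Gal23}.
The last result led to the quasiminimality of complex powers \cite{GK24}.

One can instead keep the variety arbitrary and enlarge the graph to a dense set.
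This is Kirby's method of \emph{blurring} \cite{Kir19}, which was later applied to the $j$-function \cite{AK22} and to certain correspondences between elliptic curves \cite{Dmi25}.
Eterovi\'c and Vermeulen \cite{EV26} brought it to the $p$-adic setting, for the Tate uniformization $\phi_q:\CC_p^\times\to E_q(\CC_p)$.
They show in \cite[Theorem 1.3]{EV26} that if $Q\subset E_q(\CC_p)$ is $p$-adically dense, then the points $(\bx,\phi_q(\bx)+\br)$ with $\br\in Q^n$ are $p$-adically dense in any rotund variety, and they outline how quasiminimality follows for suitable blurrings of $\phi_q$.
This method gives no information about a prescribed $\br$, such as $\br=0$.

The aim of this paper is to settle both questions for $\phi_q$ with no blurring.
Let $K$ be $\CC_p$ or $\CC$, and fix $q\in K$ with $0<|q|<1$.
An integer matrix $M$ acts on $\GG_m^n\times E_q^n$ by $M(\bx,\by)=(\bx^M,M\by)$.
An irreducible subvariety $V$ is \emph{rotund} if $\dim MV\geq\rk M$ for all such $M$.
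We call it \emph{free} if no monomial $\bx^m$ with $m\in\ZZ^n\setminus\{0\}$ is constant on $V$.
We do not need the corresponding condition on $\by$, which is usually part of freeness.

\begin{thm}[Existential closedness]\label{thm:ec}
For an irreducible subvariety $V\subset\GG_m^n\times E_q^n$ over $K$, the following are equivalent:
\begin{enumerate}
\item $V$ is free and rotund;
\item for every $\br\in E_q^n(K)$, the points of $V(K)$ of the form $(\bx,\phi_q(\bx)+\br)$ are Zariski dense in $V$.
\end{enumerate}
In particular, every free and rotund variety meets the graph of $\phi_q$.
\end{thm}

So for free varieties, the dense set $Q$ may be replaced by a single point.
Since the graph is closed, $p$-adic density must then give way to Zariski density.
Without freeness there may be no solution at all, see Remark \ref{rem:sharp}.
We obtain the solutions in the following explicit form.

\begin{thm}\label{thm:param}
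Let $V\subset\GG_m^n\times E_q^n$ be free and rotund.
Then there are $k\geq1$, an integer $n\times k$ matrix $A$, and an analytic map $\bw$ from a neighbourhood of $0\in K^k$ to $(K^\times)^n$, such that
\[
\big(\bs^A\,\bw(\bs),\ \phi_q(\bw(\bs))\big)\in V(K)
\]
for all small $\bs\in(K^\times)^k$.
The points obtained from $\bs=(q^{N_1},\ldots,q^{N_k})$, with all $N_i$ large, lie on the graph of $\phi_q$ and are Zariski dense in $V$.
\end{thm}

We then turn to quasiminimality, in the strong form which refers to automorphisms.
As in \cite{EV26}, the valuation is not part of the structure.

\begin{thm}[Quasiminimality]\label{thm:qm}
Suppose that $K=\CC_p$, or that $K=\CC$ and $E_q$ has no complex multiplication.
For every countable $B\subset K$, the group of automorphisms of $(K,+,\cdot,\phi_q)$ which fix $B$ pointwise has a co-countable orbit on $K$.
In particular, $(K,+,\cdot,\phi_q)$ is quasiminimal.
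\end{thm}

By including the coordinates of the points of $Q$ in $B$, one sees that the blurring of $\phi_q$ by any countable set $Q$, dense or not, is quasiminimal too.
We note that analyticity alone does not guarantee such a result, as Dembner \cite{Dem26} has recently constructed an entire function for which quasiminimality fails.

To illustrate the method, consider an equation $\phi_q(t)=h(\phi_q(1-t))$, where $h$ is a branch of an algebraic correspondence on $E_q$ which is analytic at the origin.
Near $t=0$ the right-hand side equals $\phi_q(w(t))$ for some analytic unit $w$.
Then $s=t/w(t)$ is a local coordinate, and $s=q^N$ is a solution for large $N$.
Looking for solutions near distant periods is the approach of \cite{BM17,AKM23}.
The difficulty, for a general $V$, is to find a place at infinity where it works.
Our main new ingredient is Proposition \ref{prop:tower}, which builds the function field of $V$ by alternating two kinds of extension.
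In the first kind, some monomials in $\bx$ can be sent to $0$ independently.
In the second, some linear combinations of the $y_i$ are unconstrained, and so can be set equal to the required values of $\phi_q$.

The argument uses that each subtorus of $\GG_m^n$ maps onto an algebraic subgroup of $E_q^n$, and that $V$ can be degenerated along subtori.
It does not cover products of Tate curves with unrelated parameters, or the complex exponential.

\subsection{Structure of the paper}
\begin{enumerate}
\item[\S\ref{sec:prelims}:] We fix notation, prove the forms of Ax's theorem that we need, and discuss the derivations which respect $\phi_q$.
\item[\S\ref{sec:val}:] We construct the tower of fields and valuations attached to a rotund variety.
\item[\S\ref{sec:ec}:] We embed this tower in a field of convergent series, and prove Theorems \ref{thm:param} and \ref{thm:ec}.
\item[\S\ref{sec:qm}:] We prove Theorem \ref{thm:qm}.
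\end{enumerate}

\section{Preliminaries}\label{sec:prelims}

\subsection{Tate uniformization}
We use the following facts from \cite[Ch.\,V]{Sil94}.
The curve $E=E_q$ has equation $\mathsf Y^2+\mathsf X\mathsf Y=\mathsf X^3+a_4(q)\mathsf X+a_6(q)$ and invariant differential $\omega=d\mathsf X/(2\mathsf Y+\mathsf X)$.
The map $\phi=\phi_q:K^\times\to E(K)$ is a surjective analytic homomorphism with kernel $q^\ZZ$, and $\phi^*\omega=du/u$.
In particular it is a local analytic isomorphism.
If $K=\CC_p$ then $j(E)$ is not integral, so $E$ has no complex multiplication.

Put $G=\GG_m\times E$, let $\Gamma\subset G(K)$ be the graph of $\phi$, and let $k_0=\QQ(a_4(q),a_6(q))$.
Whenever points of $E$ are involved, fields are assumed to contain $k_0$, and homomorphisms and derivations to be $k_0$-linear.
We write $\td$ for transcendence degree.
For $(\bx,\by)\in G^n$ and a subspace $N\subset\QQ^n$, we denote by $\bx^N$ and $N\by$ the families of all $\bx^m=\prod x_i^{m_i}$ and $m\by=\sum m_iy_i$ with $m\in N\cap\ZZ^n$.
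The action of $\mathrm{GL}_n(\ZZ)$ on $G^n$ preserves $\Gamma^n$, freeness and rotundity, and we use it to change coordinates.

\subsection{Differential forms and Ax's theorem}
Let $F/k$ be a field extension.
For $x\in F^\times$ and $y\in E(F)$ we have closed forms
\[
\dlog x=dx/x,\qquad \omega(y)=y^*\omega,\qquad \eta(x,y)=\omega(y)-\dlog x
\]
in $\Omega_{F/k}$, each of which is a homomorphism in its argument.
As we are in characteristic zero, the map $F'\otimes_F\Omega_{F/k}\to\Omega_{F'/k}$ is injective for every extension $F'/F$.
Since invariant forms trivialize the cotangent bundle, for any finite tuples $\bx$ and $\by$ we have
\begin{equation}\label{eq:span}
\dim_F\langle\dlog x_i,\ \omega(y_j)\rangle_{i,j}=\td(k(\bx,\by)/k).
\end{equation}
Recall also that the field of constants of a set of derivations of $F$ is relatively algebraically closed in $F$.
The next two lemmas are versions of results of Ax \cite{Ax71,Ax72}; see also \cite{Kir09} and \cite[Proposition 4.1]{EV26}.

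\begin{lem}\label{lem:ax}
Let $\Delta$ be a set of derivations of $F$, with field of constants $C$.
Let $(\bx,\by)\in G^n(F)$ be such that $\Delta$ annihilates each $\eta_i=\eta(x_i,y_i)$, and $\bx$ is multiplicatively independent modulo $C^\times$.
\begin{enumerate}
\item The $\eta_i$ are $F$-linearly independent in $\Omega_{F/C}$.
\item If $E$ has no complex multiplication, then $\sum c_i\dlog x_i$ is not in the $F$-span of the $\eta_i$ for any non-zero $c\in C^n$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that for $c,c'\in C^n$,
\begin{equation}\label{eq:residue}
\textstyle\sum c_i\dlog x_i=\sum c_i'\,\omega(y_i)\quad\Longrightarrow\quad c=0.
\end{equation}
Take a normal projective model of $C(\bx,\by)$ over $C$.
As $E$ is proper, each $\omega(y_i)$ is regular along every prime divisor $D$.
Taking residues gives $\sum c_i\ord_D(x_i)=0$ for all $D$.
If $c\neq0$, these equations also have a non-zero solution $m\in\ZZ^n$.
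Then $\bx^m$ has no zeros or poles, so it lies in $C$, a contradiction.

For $\partial\in\Delta$, the Lie derivative $L_\partial=d\circ\iota_\partial+\iota_\partial\circ d$ satisfies $L_\partial(f\xi)=(\partial f)\xi+fL_\partial\xi$, and it kills every closed form annihilated by $\partial$.
Suppose that $\sum f_i\eta_i=0$ is a non-trivial relation of minimal support, with one coefficient equal to $1$.
Applying the $L_\partial$ shows that all $f_i$ are in $C$, which contradicts \eqref{eq:residue}.
This proves (1).

Now suppose that $\sum c_i\dlog x_i=\sum f_i\eta_i$ with $c\neq0$.
This form is closed and annihilated by $\Delta$, so applying the $L_\partial$ and using (1) gives $f_i\in C$.
By \eqref{eq:residue} we get $f_i=-c_i$, and hence $\sum c_i\,\omega(y_i)=0$.
So a non-zero invariant form of $E^n$ vanishes on the locus $Z$ of $\by$ over $C$, which is geometrically irreducible.
It then vanishes on the abelian subvariety generated by $Z-Z$, which is therefore proper.
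As $\mathrm{End}(E)=\ZZ$, there is $m\neq0$ with $m\by$ constant on $Z$.
Then $\dlog\bx^m=-\sum m_i\eta_i$ is annihilated by $\Delta$, so $\bx^m\in C$, a contradiction.
\end{proof}

We say that $(\bx,\by)\in G^n(F)$ is \emph{rotund over $k$} if $\td(k(\bx^N,N\by)/k)\geq\dim N$ for all subspaces $N\subset\QQ^n$.
So a variety is rotund exactly when its generic point is.

\begin{lem}\label{lem:rotund}
A point $(\bx,\by)\in G^n(F)$ is rotund over $k$ if and only if the forms $\eta(x_i,y_i)$ are linearly independent in $\Omega_{F/k}$.
\end{lem}

\begin{proof}
Independence implies rotundity by \eqref{eq:span}.
For the converse we may take $F=k(\bx,\by)$.
Let $S$ be the span of the $\eta(x_i,y_i)$, let $\Delta$ be the set of $k$-derivations of $F$ annihilating $S$, and let $C$ be its field of constants.
By duality $dC\subset S$.
Let $N$ be the span of $\{m:\bx^m\in C\}$.
Then $\bx^N\subset C$ and $N\by\subset E(C)$, so $\td(C/k)\geq\dim N$ by rotundity.
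By Lemma \ref{lem:ax}(1), the image of $S$ in $\Omega_{F/C}=\Omega_{F/k}/\langle dC\rangle$ has dimension at least $n-\dim N$.
Hence $\dim S\geq n$.
\end{proof}

\subsection{Derivations respecting Tate uniformization}\label{subsec:cl}
For $u\in K^\times$ we abbreviate $\eta(u,\phi(u))$ to $\eta(u)$.
A derivation of $K$ \emph{respects $\phi$} if it annihilates every $\eta(u)$.

\begin{defn}
For $B\subset K$, let $\cl(B)$ be the set of $a\in K$ such that $da$ lies in the span of $dB$ and the forms $\eta(u)$ in $\Omega_{K/k_0}$.
\end{defn}

By linear algebra $\cl$ is a pregeometry, and $\cl(B)$ is the common kernel of the derivations which respect $\phi$ and vanish on $B$.
So a closed set $C$ is an algebraically closed field, and $u\in C^\times$ if and only if $\phi(u)\in E(C)$.
The following is the analog of a theorem of Kirby \cite{Kir10}.
For $\CC_p$, countability is also obtained in \cite{EV26} by Hensel minimality.

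\begin{lem}\label{lem:ccp}
Let $k\subset K$ be a subfield.
Every finite subset of $\cl(k)^\times$ is contained in a finite tuple $\bz$ from $\cl(k)^\times$ such that the $\eta(z_i)$ span $\Omega_{k(\bz,\phi(\bz))/k}$.
If $k$ is countable, then so is $\cl(k)$.
\end{lem}

\begin{proof}
By concatenating tuples, it is enough to treat one element $a$.
Choose a finitely generated group $X\subset K^\times$ of least rank such that $a\in X$ and $da\in\langle\eta(X)\rangle$ in $\Omega_{K/k}$.
Put $F=k(X,\phi(X))$, so that the same relation holds in $\Omega_{F/k}$.
Let $D$ be the field of constants of the $k$-derivations of $F$ annihilating $\eta(X)$.
Then $a\in D$.
The group $X/(X\cap D)$ is torsion-free; let $x_1,\ldots,x_s$ lift a basis.
In $\Omega_{F/D}$ the forms $da$ and $\eta(X\cap D)$ vanish, while the $\eta(x_i)$ are independent by Lemma \ref{lem:ax}(1).
Hence $da\in\langle\eta(X\cap D)\rangle$, and $s=0$ by minimality.
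So $D=F$, which means that $\eta(X)$ spans $\Omega_{F/k}$.
In particular $X\subset\cl(k)$, and we take for $\bz$ a tuple of generators of $X$ containing $a$.

Now let $k$ be countable and, without loss of generality, algebraically closed.
Let $Z\subset G^n$ be the locus of $(\bz,\phi(\bz))$ over $k$.
This point is smooth on $Z$, and the spanning property says that $(\bx,\by)\mapsto\by-\phi(\bx)$ is an immersion on $Z$ there.
So the point is isolated in $Z(K)\cap\Gamma^n$.
There are countably many $Z$, and each has countably many such points since $K$ is second countable.
\end{proof}

\section{Valuations on Rotund Varieties}\label{sec:val}

\subsection{Logarithmic forms}
We order $\QQ^d$ by the sign of the last non-zero coordinate.
The next lemma says that a non-zero top form built from $\dlog$'s has a non-zero iterated residue.
It is in the spirit of Deligne's theory of logarithmic forms \cite{Del71}, and we give a direct proof.

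\begin{lem}\label{lem:residue}
Let $H$ be an algebraically closed field of characteristic zero, and let $F/H$ be finitely generated of transcendence degree $d$.
Let $\xi\in\bigwedge^d(F^\times\otimes\QQ)$ have non-zero image $\dlog\xi$ in $\Omega^d_{F/H}$.
Then there is a valuation $\nu:F^\times\to\ZZ^d$, trivial on $H$, with $(\wedge^d\nu)(\xi)\neq0$.
\end{lem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial.
Write $\rho=\dlog\xi=\sum_Ic_I\dlog x_I$, where $c_I\in\QQ$ and $\dlog x_I=\bigwedge_{i\in I}\dlog x_i$.
Choose a smooth projective model $Z$ of $F$ on which the $x_i$ are morphisms to $\PP^1$, with zeros and poles inside a simple normal crossings divisor.
Let $D$ be a component of this divisor, with local ring $\cO_D$ and uniformizer $\pi$.
Write $\xi=\xi'\wedge\pi+\xi''$, where $\xi'$ and $\xi''$ only involve elements of $\cO_D^\times$.
Up to sign, the residue of $\rho$ along $D$ is $\dlog\bar\xi'$, where the bar denotes reduction to $H(D)$.
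If this is non-zero, induction gives a valuation $\bar\nu$ on $H(D)$ with $(\wedge^{d-1}\bar\nu)(\bar\xi')\neq0$.
The valuation $\nu(u\pi^e)=(\bar\nu(\bar u),e)$, where $u\in\cO_D^\times$, is then as required.

Otherwise $\rho$ is regular on $Z$, and we show that this forces $\rho=0$.
By the Lefschetz principle we may assume that $H=\CC$.
Each form $\rho\wedge\overline{\dlog x_I}$ is absolutely integrable on $Z$, since $\dlog x_I$ has logarithmic poles.
It is zero unless $x_I:Z\to(\PP^1)^d$ is dominant, in which case
\[
\int_Z\rho\wedge\overline{\dlog x_I}=\int_{(\PP^1)^d}\Tr(\rho)\wedge\overline{\dlog z_1\wedge\cdots\wedge\dlog z_d}.
\]
The trace $\Tr(\rho)$ is a square-integrable holomorphic $d$-form on a dense Zariski open set.
So it extends holomorphically to $(\PP^1)^d$, and is therefore zero.
Summing over $I$ gives $\int_Z\rho\wedge\bar\rho=0$, whence $\rho=0$.
\end{proof}

The following consequence lets us replace a tangent space by a cone of the tropicalization in a transversality statement.
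A transversality result of this kind is also central in Gallinaro's work on exponential sums \cite{Gal23}.

\begin{cor}\label{cor:transverse}
Let $H\subset F$ be algebraically closed fields of characteristic zero with $\td(F/H)=d<\infty$, let $\bx\in(F^\times)^n$, and let $F\to\FF$ be a field embedding.
Suppose that the linear map $\FF^n\to\FF\otimes_F\Omega_{F/H}$ given by $e_i\mapsto\dlog x_i$ restricts to a bijection on a subspace $S$.
Then there is a surjective valuation $\nu:F^\times\to\QQ^d$, trivial on $H$, such that the linear map $\FF^n\to\FF^d$ given by $e_i\mapsto\nu(x_i)$ also restricts to a bijection on $S$.
\end{cor}

\begin{proof}
Write a generator of $\bigwedge^dS$ as $\sum_l\lambda_l\xi_l$, with $\xi_l\in\bigwedge^d\QQ^n$ and with the $\lambda_l\in\FF$ linearly independent over $\QQ$.
We map $\xi_l$ to $\bigwedge^d(F^\times\otimes\QQ)$ by $e_i\mapsto x_i$.
By hypothesis $F$ is algebraic over $H(\bx)$, and $\dlog\xi_l\neq0$ for some $l$.
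Apply Lemma \ref{lem:residue} to this $\xi_l$ in $H(\bx)$, and extend the valuation to $F$, where its value group is $\QQ^d$.
The numbers $(\wedge^d\nu)(\xi_l)$ are rational and not all zero, so $\sum_l\lambda_l(\wedge^d\nu)(\xi_l)\neq0$.
\end{proof}

\subsection{An alternating tower}\label{subsec:tower}
Let $V\subset G^n$ be a rotund variety over $K$ of dimension exactly $n$.
Let $(\bx,\by)$ be its generic point, and put $F=K(\bx,\by)^{\alg}$.
For subspaces $M,N\subset\QQ^n$, let $F(M,N)$ be the algebraic closure of $K(\bx^M,N\by)$ in $F$.

\begin{prop}\label{prop:tower}
There are subspaces
\[
0=P_0=M_0\subseteq P_1\subseteq M_1\subseteq\cdots\subseteq P_r\subseteq M_r=\QQ^n
\]
such that the fields $F_j=F(M_j,M_{j-1})$ and $H_j=F(M_j,P_j)$ form a tower
\[
K=H_0\subseteq F_1\subseteq H_1\subseteq\cdots\subseteq F_r\subseteq H_r=F
\]
with the following properties for $1\leq j\leq r$, where $d_j=\dim(M_j/P_j)$.
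\begin{enumerate}
\item We have $\td(F_j/H_{j-1})=d_j$, and there is a valuation $\nu_j:F_j^\times\to\QQ^{d_j}$, trivial on $H_{j-1}$, such that $m\mapsto\nu_j(\bx^m)$ induces an isomorphism $M_j/P_j\to\QQ^{d_j}$.
\item We have $\td(H_j/F_j)=\dim(P_j/M_{j-1})$.
\end{enumerate}
\end{prop}

We will choose the $M_j$ so that an associated graded version of $V$ is still rotund.
This idea is borrowed from Langton's semistable reduction for vector bundles \cite{Lan75}.

\begin{proof}
\emph{Step 1: choosing the $M_j$.}
By a filtration we mean a non-decreasing sequence $(M_j)_{j\in\ZZ}$ of subspaces of $\QQ^n$, equal to $0$ for $j\ll0$ and to $\QQ^n$ for $j\gg0$.
Define
\[
\mu(M_\bullet)=\sum_{j\in\ZZ}\big(\td(F(M_j,M_{j-1})/K)-\dim M_{j-1}\big).
\]
Almost all terms vanish since $\dim V=n$, and all are non-negative by rotundity.
Fix a filtration minimizing $\mu$.
Shifting the indices does not change $\mu$, so we may assume that $M_0=0$ and $M_r=\QQ^n$.
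Define $F_j=F(M_j,M_{j-1})$ for all $j$, so that $F_0=K$ and $F_{r+1}=F$.

Any subspaces $N_j$ with $M_{j-1}\subseteq N_j\subseteq M_j$ form a filtration, and $F(N_j,N_{j-1})\supseteq F_{j-1}$.
Comparing $\mu(N_\bullet)$ with $\mu(M_{\bullet-1})$ term by term, minimality gives
\begin{equation}\label{eq:minimal}
\sum_j\td\big(F(N_j,N_{j-1})/F_{j-1}\big)\geq\sum_j\dim(N_j/M_{j-1}).
\end{equation}

\emph{Step 2: the graded point.}
After changing coordinates, $M_j=Q_1\oplus\cdots\oplus Q_j$, where each $Q_j$ is spanned by standard basis vectors.
Let $\FF=F(T_1,\ldots,T_n)^{\alg}$, with the $T_i$ indeterminates.
For $1\leq j\leq r+1$ choose an embedding $\sigma_j:F_j\to\FF$ which is the identity on $F_{j-1}$ and sends a transcendence basis of $F_j/F_{j-1}$ to some of the $T_i$.
As $\td(F/K)=n$, we can use each $T_i$ exactly once.
Then
\[
\Omega_{\FF/F}=\bigoplus_{j=1}^{r+1}\Omega_j,\qquad\text{where }\Omega_j=\FF\otimes_{\sigma_j}\Omega_{F_j/F_{j-1}}.
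\]
For $e_i\in Q_j$ put $x_i'=\sigma_j(x_i)$ and $y_i'=\sigma_{j+1}(y_i)$.
Define linear maps $\alpha,\beta:\FF^n\to\Omega_{\FF/F}$ by $\alpha(e_i)=\dlog x_i'$ and $\beta(e_i)=\omega(y_i')$.
They are homogeneous, in the sense that $\alpha(Q_j)\subset\Omega_j$ and $\beta(Q_j)\subset\Omega_{j+1}$.

We claim that $(\bx',\by')$ is rotund over $F$.
By \eqref{eq:span}, we must show for every subspace $N\subset\QQ^n$ that the $\FF$-span $S(N)$ of $\alpha(N)\cup\beta(N)$ has dimension at least $\dim N$.
For a subspace $W$ of a graded vector space, let $W^{\mathrm{top}}$ be the span of the highest-degree components of its elements.
It is graded and has the same dimension as $W$.
Homogeneity gives $S(N^{\mathrm{top}})\subseteq S(N)^{\mathrm{top}}$, so we may assume that $N$ is graded.
Put $N_j=M_{j-1}+(N\cap Q_j)$.
By \eqref{eq:span}, the part of $S(N)$ in $\Omega_j$ has dimension $\td(F(N_j,N_{j-1})/F_{j-1})$.
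So the claim follows from \eqref{eq:minimal}.

Lemma \ref{lem:rotund} now shows that $\beta-\alpha:\FF^n\to\Omega_{\FF/F}$ is injective, and hence bijective.

\emph{Step 3: choosing the $P_j$.}
We construct $P_j=M_{j-1}\oplus\bar P_j$, with $\bar P_j\subseteq Q_j$, by induction.
We maintain the condition that the map
\[
\theta_j:\FF\bar P_{j-1}\oplus\bigoplus_{i\geq j}\FF Q_i\longrightarrow\bigoplus_{i\geq j}\Omega_i,
\]
given by $\beta-\alpha$ followed by projection, is bijective.
For $j=1$ and $\bar P_0=0$ this is Step 2.

Suppose that $\theta_j$ is bijective, where $1\leq j\leq r+1$.
On $\FF\bar P_{j-1}$ it agrees with $\beta$, and takes values in $\Omega_j$.
By \eqref{eq:span} we get $\td(H_{j-1}/F_{j-1})=\dim\bar P_{j-1}$, which is property (2) for $j-1$.
Moreover, the quotient of $\Omega_j$ by $\beta(\FF\bar P_{j-1})$ is $\bar\Omega_j=\FF\otimes_{\sigma_j}\Omega_{F_j/H_{j-1}}$.
So $\theta_j$ induces a bijection
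\[
(\pi_1,\pi_2):\bigoplus_{i\geq j}\FF Q_i\longrightarrow\bar\Omega_j\oplus\bigoplus_{i>j}\Omega_i.
\]
If $j=r+1$ the source is zero, so $H_r=F$ and we are done.

Otherwise, let $S=\ker\pi_2$ and $d=\td(F_j/H_{j-1})$.
The map $\pi_2$ is surjective, and $\pi_1:S\to\bar\Omega_j$ is bijective.
Now $\pi_1$ is the projection to $\FF Q_j$ followed by $e_i\mapsto-\dlog x_i$.
So $S$ projects isomorphically onto a subspace $S'\subseteq\FF Q_j$, to which Corollary \ref{cor:transverse} applies for the extension $F_j/H_{j-1}$.
We obtain a valuation $\nu_j$ such that the linear map $Q_j\to\QQ^d$ given by $e_i\mapsto\nu_j(x_i)$ induces a bijection $S'\to\FF^d$.
Let $\bar P_j\subseteq Q_j$ be the kernel of this map.
Property (1) holds for $j$, since $\bx^{M_{j-1}}\subset H_{j-1}$.
Finally, $\FF\bar P_j\oplus\bigoplus_{i>j}\FF Q_i$ is a complement of $S$.
So the restriction of $\pi_2$ to it, which is $\theta_{j+1}$, is bijective.
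\end{proof}

\section{Existence of Solutions}\label{sec:ec}

\subsection{Convergent Puiseux series}
Consider the Hahn field $K((t^{\QQ^k}))$ with its valuation $v$, where $\QQ^k$ is ordered as before.
A \emph{positive basis} is a basis $\gamma_1,\ldots,\gamma_k$ of $\QQ^k$ consisting of positive elements.
For each positive basis, the ring $K\{s_1,\ldots,s_k\}$ of power series converging near $0$ embeds in the Hahn field by $s_i\mapsto t^{\gamma_i}$.
Let $\cO_k$ be the union of these subrings, and let $L_k=\bigcup_\gamma t^\gamma\cO_k$.
So $K=L_0\subset L_1\subset\cdots$.

\begin{lem}\label{lem:puiseux}
The union defining $\cO_k$ is directed, and $L_k$ is an algebraically closed field with valuation ring $\cO_k$.
\end{lem}

\begin{proof}
We show by induction on $k$ that any finite set $B$ of non-negative elements of $\QQ^k$ lies in the monoid generated by a positive basis.
Write the last coordinate of $b\in B$ as $n_b/e$, with a common denominator $e$.
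Take $\gamma_k=(\gamma,1/e)$, with $\gamma\in\QQ^{k-1}$ so small that $b-n_b\gamma_k\geq0$ for all $b\in B$.
These differences lie in $\QQ^{k-1}$, and we apply induction to them.
Directedness follows.

A non-zero $f\in K\{\bs\}$ can be written as $\sum_a\bs^af_a$, where $a$ runs over the finitely many coordinatewise minimal exponents of $f$, and each $f_a\in K\{\bs\}$ has non-zero constant term.
Dividing by the $\bs^a$ of least valuation gives an element of $\cO_k$ with non-zero constant term, that is, a unit.
So $L_k$ is a field with valuation ring $\cO_k$.
It is henselian, because each $K\{\bs\}$ is.
Its value group is divisible and its residue field is algebraically closed of characteristic zero, so it is algebraically closed.
\end{proof}

Composition of analytic germs extends $\phi$ to a homomorphism $\phi:\cO_k^\times\to E(L_k)$.
It is surjective.
Indeed $E(L_k)=E(\cO_k)$ by properness, so a point of $E(L_k)$ is an analytic germ with values in $E$, and such a germ lifts along $\phi$.

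For $1\leq l\leq k$, let $\partial_l$ be the derivation of $L_k$ which multiplies each term $ct^\gamma$ by the $l$-th coordinate of $\gamma$.
On $K\{\bs\}$ it is a linear combination of the $s_i\,\partial/\partial s_i$.
The common constants of the $\partial_l$ form the field $K$.
By the chain rule, the $\partial_l$ annihilate $\eta(u,\phi(u))$ for $u\in\cO_k^\times$.
For $z\in L_k^\times$, the vector $(\partial_lz/z)_l$ has entries in $\cO_k$ and constant term $v(z)$.

\begin{lem}\label{lem:as}
Let $F'$ be a field with $K\subseteq F'\subseteq L_k$ whose value group spans $\QQ^k$.
Let $u_1,\ldots,u_c\in F'\cap\cO_k^\times$ be multiplicatively independent modulo $K^\times$, with $\phi(u_i)\in E(F')$.
Then $\td(F'/K)\geq c+k$.
\end{lem}

\begin{proof}
The $c$ forms $\eta(u_i,\phi(u_i))\in\Omega_{F'/K}$ are independent by Lemma \ref{lem:ax}(1), and they are annihilated by the $\partial_l$.
If $z_1,\ldots,z_k\in F'$ have independent valuations, then the matrix $(\partial_lz_i/z_i)$ is invertible.
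So the $\dlog z_i$ give $k$ further independent forms.
\end{proof}

\subsection{Solutions at infinity}
We first solve only the equations $m\by=\phi(\bx^m)$ for which $\bx^m$ is a unit.

\begin{prop}\label{prop:embed}
Let $V\subset G^n$ be free and rotund of dimension $n$, with generic point $(\bx,\by)$.
Then for some $k$ there is a $K$-embedding $\iota:K(V)\to L_k$ such that the $v(\iota x_i)$ span $\QQ^k$, and $\iota(m\by)=\phi(\iota\bx^m)$ for every $m\in\ZZ^n$ with $v(\iota\bx^m)=0$.
\end{prop}

\begin{proof}
Take the tower from Proposition \ref{prop:tower}, and put $\kappa_j=d_1+\cdots+d_j$.
By induction on $j$ we construct compatible embeddings $\iota:H_j\to L_{\kappa_j}$ such that:
\begin{enumerate}
\item[(a)] the linear map $\lambda_j:M_j\to\QQ^{\kappa_j}$ given by $m\mapsto v(\iota\bx^m)$ is surjective;
\item[(b)] the group $U_j=\ZZ^n\cap\ker\lambda_j$ lies in $P_j$, and $\iota(m\by)=\phi(\iota\bx^m)$ for $m\in U_j$.
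\end{enumerate}
The case $j=0$ is trivial, and $j=r$ gives the result.
Suppose that $\iota$ is defined on $H_{j-1}$.

We first extend it to $F_j$.
Choose $z_1,\ldots,z_{d_j}\in F_j$ whose values under $\nu_j$ form the standard basis.
They are a transcendence basis over $H_{j-1}$.
Send them to the monomials $t^\gamma$, with $\gamma$ running over the last $d_j$ standard basis vectors of $\QQ^{\kappa_j}$, and extend to an embedding $\iota:F_j\to L_{\kappa_j}$ using Lemma \ref{lem:puiseux}.
The valuation $v\circ\iota$, taken modulo the convex subgroup $\QQ^{\kappa_{j-1}}$, agrees with $\nu_j$ on $H_{j-1}(\bz)$.
All extensions of a valuation to an algebraic closure are conjugate.
So after precomposing $\iota$ with an automorphism of $F_j$ over $H_{j-1}(\bz)$, the two agree on $F_j$.

By Proposition \ref{prop:tower}(1) and the surjectivity of $\lambda_{j-1}$, we see that (a) holds and that $P_j=M_{j-1}+\ker\lambda_j$.
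Extend a basis $m_1,\ldots,m_a$ of $U_{j-1}=U_j\cap M_{j-1}$ to a basis $m_1,\ldots,m_{a+b}$ of $U_j$.
The last $b$ vectors give a basis of $P_j/M_{j-1}$.
Adding up transcendence degrees in the tower, we find
\[
\td(F_j/K)=\dim M_j-b=a+\kappa_j.
\]
Put $u_i=\iota\bx^{m_i}$.
These are units, and they are multiplicatively independent modulo $K^\times$ because $V$ is free.
For $i\leq a$ we have $\phi(u_i)\in E(\iota F_j)$ by induction.
So Lemma \ref{lem:as} gives
\[
\td\big(\iota(F_j)(\phi(u_{a+1}),\ldots,\phi(u_{a+b}))/K\big)\geq a+b+\kappa_j.
\]
Hence $(\phi(u_{a+1}),\ldots,\phi(u_{a+b}))$ is a generic point of $E^b$ over $\iota F_j$.
By Proposition \ref{prop:tower}(2), the point $(m_{a+1}\by,\ldots,m_{a+b}\by)$ is generic in $E^b$ over $F_j$, and $H_j$ is algebraic over the field it generates over $F_j$.
We can therefore extend $\iota$ to $H_j$ so that it sends the second point to the first.
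This gives (b).
\end{proof}

The remaining equations are solved by a change of variables.

\begin{proof}[Proof of Theorem \ref{thm:param}]
We first reduce to the case $\dim V=n$.
Let $\dim V=n+e$, and let $(\bx,\by)$ be the generic point.
By Lemma \ref{lem:rotund} there are $h_1,\ldots,h_e\in K(V)$ such that the $\eta(x_i,y_i)$ and the $dh_l$ form a basis of $\Omega_{K(V)/K}$.
For non-constant $h$, the elements $h-c$ with $c\in K$ are multiplicatively independent modulo $K^\times$.
So after subtracting constants from the $h_l$, we may assume that $(\bx,\mathbf h)$ is multiplicatively independent modulo $K^\times$.
The locus of $((\bx,\mathbf h),(\by,\mathbf 0))$ in $G^{n+e}$ is then free, has dimension $n+e$, and is rotund by Lemma \ref{lem:rotund}.
It projects dominantly to $V$, so the theorem for this locus implies the theorem for $V$.

Now let $\dim V=n$, and use Proposition \ref{prop:embed} to view $K(V)$ inside $L_k$.
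After changing coordinates, $v(x_1),\ldots,v(x_k)$ is a basis of $\QQ^k$, while for $i>k$ we have $v(x_i)=0$ and $y_i=\phi(x_i)$.
For a suitable positive basis, we can write
\[
x_i=\bs^{a_i}u_i,\qquad y_i=\phi(w_i),\qquad\text{with } a_i\in\ZZ^k \text{ and } u_i,w_i\in K\{\bs\}^\times,
\]
where $a_i=0$ and $w_i=u_i$ for $i>k$.
The group $K\{\bs\}^\times$ is divisible and $a_1,\ldots,a_k$ are linearly independent.
So there are units $g_1,\ldots,g_k$ with $\mathbf g^{a_i}=u_i/w_i$ for all $i$.
By the inverse function theorem, the $s_lg_l$ are analytic coordinates at $0$.
Renaming them $s_l$, we get
\[
\bx=\bs^A\,\bw(\bs),\qquad\by=\phi(\bw(\bs)),
\]
where $A$ has rows $a_i$.
Since this is a generic point of $V$, a polynomial in the coordinates of $G^n$ (multihomogeneous in those of $E^n$) vanishes on $V$ if and only if it becomes zero in $K\{\bs\}[1/s_1\cdots s_k]$ under this substitution.
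In particular, small values $\bs\in(K^\times)^k$ give points of $V(K)$.

If all $s_l$ are in $q^\ZZ$, then $\phi(\bs^A)=0$, so the corresponding point lies in $\Gamma^n$.
By the identity principle, applied one variable at a time, a non-zero convergent series cannot vanish on $\{q^N:N\geq N_0\}^k$.
So these points are Zariski dense in $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ec}]
If $V$ is free and rotund, then so is its translate by $(\mathbf 1,-\br)$.
So (1) implies (2) by Theorem \ref{thm:param}.

Assume (2).
If $\bx^m=c$ on $V$ with $m\neq0$, then by density $m\by=\phi(c)+m\br$ on $V$ for every $\br$, which is absurd.
So $V$ is free.
By Lemma \ref{lem:ccp}, there are a countable closed field $C$ over which $V$ is defined, and $u_1,\ldots,u_n$ which are $\cl$-independent over $C$.
Take $(\bx,\by)\in V(K)$ with $\by=\phi(\bx)+\phi(\mathbf u)$.
The forms $\eta(x_i,y_i)=\eta(x_iu_i)+\dlog u_i$ are independent in $\Omega_{K/C}$.
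So this point is rotund over $C$ by Lemma \ref{lem:rotund}, and therefore $V$ is rotund.
\end{proof}

\begin{remark}\label{rem:sharp}
The surface in $G^2$ given by $x_1=1$ and $x_2=\mathsf X(y_1)$ is rotund by Lemma \ref{lem:rotund}.
It does not meet $\Gamma^2$, because $\mathsf X$ has a pole at $\phi(1)$.
So freeness cannot be dropped even if one only asks for a single solution.
It is not needed after blurring.
Indeed, for any rotund $V$, Lemma \ref{lem:rotund} shows that $\by-\phi(\bx)$ is a submersion, hence an open map, on a dense Zariski open subset.
This recovers \cite[Theorem 1.3]{EV26}.
\end{remark}

\section{Quasiminimality}\label{sec:qm}

In this section $E$ has no complex multiplication.
The passage from existential closedness to quasiminimality is due to Bays and Kirby \cite[Theorem 1.9]{BK18}.
That theorem concerns $\CC$, and the conventions of their paper ask that $E$ be defined over a number field, so we give a proof in our setting.
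We follow their strategy of working over a countable closed field, but use a Wronskian where they use weak Zilber--Pink.

\subsection{Strong subgroups}
From now on $C$ and $C'$ denote countable $\cl$-closed subfields of $K$.

\begin{defn}
A \emph{$C$-group} is a divisible group $X$ with $C^\times\subseteq X\subset K^\times$ such that $\ell(X)=\dim_\QQ(X/C^\times)$ is finite.
A \emph{basis} of $X$ is a tuple lifting a basis of $X/C^\times$.
We put $C\langle X\rangle=C(X,\phi(X))$, and write $d(X)$ for the $\cl$-dimension of $X$ over $C$.
\end{defn}

Let $\bz$ be a basis of $X$, and let $\bb$ be a tuple from $C\langle X\rangle$ which is a $\cl$-basis of $\cl(X)$ over $C$.
By Lemma \ref{lem:ax}(1) and the definition of $\cl$, the forms $\eta(z_i)$ and $db_l$ are linearly independent in $\Omega_{K/C}$.
Hence
\begin{equation}\label{eq:schanuel}
\td(C\langle X\rangle/C)\geq\ell(X)+d(X).
\end{equation}
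We call $X$ \emph{strong} if equality holds, that is, if these forms are a basis of $\Omega_{C\langle X\rangle/C}$.

For any finite tuple $\bb$, every finite subset of $\cl(C\bb)^\times$ lies in a strong $C$-group $X\subset\cl(C\bb)$.
Indeed, we may assume that $\bb$ is $\cl$-independent over $C$ and is part of the given set.
Apply Lemma \ref{lem:ccp} over $C(\bb)$, and let $X$ be the $C$-group generated by the resulting tuple.
Then $\eta(X)$ and the $db_l$ span $\Omega_{C\langle X\rangle/C}$, so $X$ is strong.

The next lemma shows that a Zariski open condition is enough to make a solution generic.

\begin{lem}\label{lem:wronskian}
Let $X$ be a strong $C$-group with basis $\bz=(z_1,\ldots,z_n)$, and put $F=C(\bz,\phi(\bz))$.
Let $b_1,\ldots,b_d\in F$ be a $\cl$-basis of $\cl(X)$ over $C$.
Then any finite subset of $F$ lies in a finitely generated $C$-algebra $R$ with fraction field $F$, with $\bb\in R^d$ and $(\bz,\phi(\bz))\in G^n(R)$, for which the following holds.

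Let $g:R\to K$ be a homomorphism such that $g(C)=C'$ is closed, $g(\bz,\phi(\bz))\in\Gamma^n$, and $g(\bb)$ is $\cl$-independent over $C'$.
Then $g$ is injective, and $g(\bz)$ is a basis of a strong $C'$-group.
\end{lem}

\begin{proof}
The $\eta(z_i)$ and $db_l$ form a basis of $\Omega_{F/C}$.
Let $D_1,\ldots,D_d$ be the $C$-derivations of $F$ which annihilate the $\eta(z_i)$ and satisfy $D_lb_{l'}=\delta_{ll'}$.
If they all kill $f$, then $df$ is in the span of the $\eta(z_i)$, so $f\in\cl(C)=C$.

Let $W\subseteq F^n$ be the span of the vectors $(D_lz_i/z_i)_i$ and all their iterated derivatives.
Then $W$, and hence $W^\perp$, is stable under the $D_l$.
If $W^\perp\neq0$, then an element $c\in W^\perp$ of minimal support with one entry equal to $1$ lies in $C^n$.
The form $\sum c_i\dlog z_i$ is annihilated by every $D_l$, so it is in the span of the $\eta(z_i)$.
This contradicts Lemma \ref{lem:ax}(2).
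So $W=F^n$, and some $n$ of the vectors listed above have non-zero determinant $\delta$.
Choose $R$ containing the given data, and localize so that $\delta\in R^\times$ and $\Omega_{R/C}$ is free on the $\eta(z_i)$ and $db_l$.
Then $D_lR\subseteq R$.

Given $g$, choose $C'$-derivations $\partial_l$ of $K$ respecting $\phi$, with $\partial_lg(b_{l'})=\delta_{ll'}$.
Then $g\circ D_l=\partial_l\circ g$, as both are derivations $R\to K$ and they agree on a basis of $\Omega_{R/C}$.
If $g(\bz)^m\in C'$, then $m$ is orthogonal to the vectors $(\partial_lg(z_i)/g(z_i))_i$ and to all their derivatives.
Since $g(\delta)\neq0$, we get $m=0$.
So $g(\bz)$ is a basis of a $C'$-group $X'$.
The $n+d$ forms $\eta(g(z_i))$ and $dg(b_l)$ are independent in $\Omega_{K/C'}$, so $\td(g(R)/C')\geq n+d=\dim R$.
Hence $g$ is injective.
It follows that $C'\langle X'\rangle$ contains $g(\bb)$ and has transcendence degree $n+d$ over $C'$, so $X'$ is strong by \eqref{eq:schanuel}.
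\end{proof}

\subsection{Kummer theory}
We use the following theorem of Bays, Gavrilovich and Hils.

\begin{thm}[\cite{BGH14}]\label{thm:bgh}
Let $S$ be a semiabelian variety over an algebraically closed field, and let $Z\subseteq S$ be an irreducible subvariety which lies in no coset of a proper algebraic subgroup.
Then the number of irreducible components of $[m]^{-1}Z$ is bounded independently of $m\geq1$.
\end{thm}

\begin{defn}
Let $X\subseteq Y$ be $C$-groups.
A tuple $\bx\in Y^n$ lifting a basis of $Y/X$ is \emph{good} if, for each $m\geq1$, all points of $[m]^{-1}(\bx,\phi(\bx))\subset G^n(K)$ are conjugate over $C\langle X\rangle(\bx,\phi(\bx))$.
\end{defn}

\begin{lem}\label{lem:good}
Let $\bx$ lift a basis of $Y/X$.
For all sufficiently divisible $e$, any tuple of $e$-th roots of $\bx$ is good.
\end{lem}

\begin{proof}
Let $\ba$ be a basis of $X$, put $\bz=(\ba,\bx)$, and let $Z\subset G^N$ be the locus of $(\bz,\phi(\bz))$ over $C$.
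A connected algebraic subgroup of $G^N$ is the product of a subtorus and an abelian subvariety.
So if $Z$ were in a proper coset, there would be a non-zero $m\in\ZZ^N$ with $\bz^m\in C$ or $\phi(\bz^m)\in E(C)$.
Both are impossible, so Theorem \ref{thm:bgh} applies to $Z$.

The absolute Galois group of $C(\bz,\phi(\bz))$ acts on the division points of $(\bz,\phi(\bz))$ by translations, through a closed subgroup $I$ of $T^N$, where $T=\varprojlim G[m]$.
The index of the image of $I$ in $G^N[m]$ is the number of components of $[m]^{-1}Z$.
So $I$ has finite index, and it contains $0\times eT^n$ whenever $e$ is a multiple of that index.
This subgroup fixes $C\langle X\rangle$ and each $e$-division point of $(\bx,\phi(\bx))$, and it acts transitively on the $m$-division points of such a point.
\end{proof}

\begin{defn}
A \emph{$\phi$-isomorphism} is a field isomorphism $f:C\langle X\rangle\to C'\langle X'\rangle$, with $X$ and $X'$ strong, such that $f(C)=C'$, $f(X)=X'$, and $f\circ\phi=\phi\circ f$ on $X$.
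\end{defn}

\begin{lem}\label{lem:roots}
Let $f$ be as above, let $Y\supseteq X$ be strong, and let $\bx$ be good for $Y/X$.
Suppose that $f$ extends to an embedding of $C\langle X\rangle(\bx,\phi(\bx))$ in $K$ which sends $(\bx,\phi(\bx))$ to $(\bx',\phi(\bx'))$, and that the $C'$-group generated by $X'$ and $\bx'$ is strong.
Then this embedding extends to a $\phi$-isomorphism on $C\langle Y\rangle$.
\end{lem}

\begin{proof}
Choose compatible systems of roots $\bx_m$ of $\bx$ and $\bx_m'$ of $\bx'$.
By goodness, for each $m$ the embedding extends by $(\bx_m,\phi(\bx_m))\mapsto(\bx_m',\phi(\bx_m'))$.
These extensions are compatible, and $Y$ is generated by $X$ and the $\bx_m$, so their union is as required.
\end{proof}

\subsection{Back and forth}

\begin{prop}\label{prop:extend}
Let $f:C\langle X\rangle\to C'\langle X'\rangle$ be a $\phi$-isomorphism.
\begin{enumerate}
\item If $x\notin\cl(X)$ and $x'\notin\cl(X')$, then the $C$-group $Y$ generated by $X$ and $x$ is strong, and $f$ extends to a $\phi$-isomorphism on $C\langle Y\rangle$ with $x\mapsto x'$.
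\item For every strong $C$-group $Y\supseteq X$, the map $f$ extends to a $\phi$-isomorphism on $C\langle Y\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $A=C\langle X\rangle^{\alg}$ and $A'=C'\langle X'\rangle^{\alg}$, and extend $f$ to $\bar f:A\to A'$.

In (1), inequality \eqref{eq:schanuel} shows that $(x,\phi(x))$ is generic in $G$ over $A$ and that $Y$ is strong, and likewise for $x'$.
All division points of a generic point are generic, so $x$ is good and Lemma \ref{lem:roots} applies.

For (2) we use induction on $n=\dim_\QQ(Y/X)$.
By (1) and induction we may assume that $Y\subset\cl(X)$.
Suppose that some $x\in Y\setminus X$ lies in $A$.
Replacing $x$ by a root, we may assume that it is good for $Y_1/X$, where $Y_1$ is the $C$-group generated by $X$ and $x$.
By \eqref{eq:schanuel}, the point $\phi(x)$ is generic in $E$ over $A$, and $Y_1$ is strong.
The same holds for $x'=\bar f(x)\in A'\setminus X'$.
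So Lemma \ref{lem:roots} extends $f$ to $C\langle Y_1\rangle$, and we conclude by induction.

We may therefore assume that $Y\cap A=X$.
Let $\bx$ be good for $Y/X$, and let $V\subset G^n$ be the locus of $(\bx,\phi(\bx))$ over $A$.
Then $V$ is free, and $\dim V=n$ as $X$ and $Y$ are strong.
It is rotund by \eqref{eq:schanuel}, applied to the $C$-groups between $X$ and $Y$.
So $\bar f(V)$ is a free and rotund variety over $K$.

Let $\ba$ be a basis of $X$, and let $\bb\subseteq\ba$ be a $\cl$-basis over $C$.
The forms $\eta(f(a_i))$ and $df(b_l)$ are a basis of $\Omega_{C'\langle X'\rangle/C'}$.
So $X'\subset\cl(C'f(\bb))$, and since $X'$ is strong, $f(\bb)$ is $\cl$-independent over $C'$.
Take $R$ from Lemma \ref{lem:wronskian} for $Y$, the basis $(\ba,\bx)$, and $\bb$.
It is contained in the coordinate ring $A[V^\circ]$ of some dense affine open $V^\circ\subseteq V$.
By Theorem \ref{thm:ec}, the variety $\bar f(V^\circ)$ has a $K$-point $(\bx',\phi(\bx'))$.
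Evaluation at this point is a homomorphism $g:A[V^\circ]\to K$ extending $\bar f$.
By Lemma \ref{lem:wronskian}, the tuple $(f(\ba),\bx')$ is a basis of a strong $C'$-group.
Then \eqref{eq:schanuel} gives $\td(A'(\bx',\phi(\bx'))/A')\geq n$, so $g$ is injective.
Lemma \ref{lem:roots} finishes the proof.
\end{proof}

Any strong $C$-group can be enlarged to one containing a given element of $K^\times$.
So by Proposition \ref{prop:extend}, the $\phi$-isomorphisms form a back-and-forth system, and each of them is a partial elementary map of $(K,+,\cdot,\phi)$.
Together with part (1), this already shows that definable subsets of $K$ are countable or co-countable.
To obtain automorphisms we use the following result.

\begin{thm}[{\cite[\S2]{BHHKK14}, \cite[Theorem 16]{Hay16}}]\label{thm:qps}
Let $\mathcal M$ be an uncountable structure in a countable language, with a pregeometry $\cl$ in which finite sets have countable closure.
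Assume the following, where a partial embedding is a partial map $\mathcal M\to\mathcal M$ preserving quantifier-free formulas.
\begin{enumerate}
\item Partial embeddings preserve the relations $a\in\cl(\bb)$.
\item If $f:C\to C'$ is an isomorphism of countable closed sets, $a\notin C$ and $a'\notin C'$, then $f\cup\{(a,a')\}$ is a partial embedding.
\item Let $C$ and $C'$ be countable closed sets or empty, let $\bb$ be a finite tuple, and let $f$ be a partial embedding on $C\bb$ with $f(C)=C'$.
Then for every $a\in\cl(C\bb)$, the map $f$ extends to a partial embedding on $C\bb a$.
\end{enumerate}
Then every bijection between two $\cl$-bases of $\mathcal M$ extends to an automorphism.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:qm}]
The field $C_0=\cl(B)$ is countable by Lemma \ref{lem:ccp}.
Expand $(K,+,\cdot,\phi)$ by constants for $C_0$, and then by a predicate for each formula.
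The partial embeddings are now the partial elementary maps over $C_0$.
We check the conditions of Theorem \ref{thm:qps} for the pregeometry $\cl(C_0\cup{-})$.

For (1), suppose that $a\in\cl(C_0\bb)$.
A relation $da=\sum f_l\,db_l+\sum h_i\,\eta(z_i)$ then holds in $\Omega_{R/C_0}$, for some finitely generated $C_0$-algebra $R\subset K$ over which all its terms are defined.
Any $C_0$-homomorphism $g:R\to K$ sending each $(z_i,\phi(z_i))$ into $\Gamma$ transports this relation, so that $g(a)\in\cl(C_0\,g(\bb))$.
The existence of such a $g$ with prescribed values at $a$ and $\bb$ is a first-order condition on these values, and it is satisfied by $(a,\bb)$.
This proves (1).

Condition (2) is Proposition \ref{prop:extend}(1) with $X=C^\times$.

In (3), the empty case reduces to the case $C=C'=C_0$.
Choose a strong $C$-group $X\subset\cl(C\bb)$ containing the non-zero entries of $(a,\bb)$.
By Lemma \ref{lem:good} it has a basis $\bz$ which is good for $X/C^\times$ and such that $C(\bz)$ contains $a$ and $\bb$.
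Take $R$ containing $a$ and $\bb$ from Lemma \ref{lem:wronskian}, for a subtuple $\bb_0$ of $\bb$ which is a $\cl$-basis over $C$.
There is a $C$-homomorphism $R\to K$ fixing $\bb$ and sending each $(z_i,\phi(z_i))$ into $\Gamma$, namely the inclusion.
This is a first-order statement over $C\bb$.
So there is a homomorphism $g:R\to K$ which extends $f$ and sends each $(z_i,\phi(z_i))$ into $\Gamma$.
By (1), applied to $f^{-1}$, the tuple $f(\bb_0)$ is $\cl$-independent over $C'$.
Lemmas \ref{lem:wronskian} and \ref{lem:roots} now show that $g$ extends to a $\phi$-isomorphism.
This map is elementary and is defined at $a$, which proves (3).

Finally, let $a,a'\in K\setminus C_0$.
Each is part of a basis, and there is a bijection between these bases taking $a$ to $a'$.
By Theorem \ref{thm:qps}, some automorphism fixing $C_0$ pointwise takes $a$ to $a'$.
So $K\setminus C_0$ lies in a single orbit.
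\end{proof}

\end{document}
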